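\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\et}{\mathrm{\acute{e}t}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\sEnd}{\mathcal{E}\!\mathit{nd}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
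\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Pic}{Pic}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheoremstyle{para}{8pt}{6pt}{}{}{\bfseries}{}{.5em}{\thmnumber{#2.}\thmnote{ #3.}}
\theoremstyle{para}
\newtheorem{pp}[thm]{}
\numberwithin{equation}{thm}

\begin{document}

\title{Purity for the Brauer group via elementary modifications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14F22; Secondary 13H05, 14F20, 16H05.}
\keywords{Brauer group, blowup, elementary modification, punctured spectrum, purity.}

\begin{abstract}
Brauer classes on a regular scheme extend uniquely across closed subsets of codimension $\ge 2$. The proof of this theorem was completed by \v{C}esnavi\v{c}ius, who combined results of Gabber with the theory of perfectoid spaces. We give a proof based on vector bundles, Hensel's lemma, and Grothendieck's existence theorem. It assumes no known case of purity and treats all characteristics and all primes at once. In the essential case, that of dimension $4$, we lower a pair of integers attached to a bundle by alternating blowups of regular surfaces with elementary modifications.
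\end{abstract}

\maketitle
\tableofcontents

\section{The purity theorem and its proofs}

Purity for the Brauer group was raised as a question by Auslander--Goldman \cite{AG60} and conjectured by Grothendieck \cite[\S6]{Gro68}. After work of Gabber, its last cases were settled by \v{C}esnavi\v{c}ius \cite{Ces19}. The aim of this paper is an elementary proof of the whole statement.

\begin{thm}[Theorem \ref{global}]\label{main}
Let $Z$ be a closed subscheme of a locally Noetherian scheme $X$. If the rings $\cO_{X,z}$ with $z\in Z$ are all regular of dimension $\ge 2$, then the restriction map
\[
H^q_\et(X,\bG_m)\to H^q_\et(X\setminus Z,\bG_m)
\]
is bijective for $q=2$ and injective for $q=3$.
\end{thm}

We also recover the version for tori and the description of the Brauer group by means of height $1$ points (see \S\ref{sec-global}). All of these follow formally from the local case.

\begin{thm}[Theorem \ref{local-pf}]\label{local}
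If $U_R$ is the punctured spectrum of a strictly Henselian, regular, local ring $R$ with $\dim R\ge 2$, then $H^2_\et(U_R,\bG_m)=0$.
\end{thm}

The earlier work on Theorem \ref{local} includes two complete proofs, the only ones we know of.
\begin{enumerate}[label=(\roman*)]
\item Grothendieck treated dimension $2$ in \cite[6.1]{Gro68}. Gabber treated dimension $3$ in \cite[Ch.~I]{Gab81}, classes of invertible order through his absolute purity theorem \cite{Fuj02}, and further cases in \cite{Gab93}. He announced others, among them dimension $\ge 5$, in \cite{Gab04}.
\item The proof in \cite{Ces19} takes dimension $\le 3$ and absolute purity as inputs. It passes to a perfectoid ring by using the Grothendieck--Lefschetz theorem for complete intersections, Gabber's theorem on representing Brauer classes by Azumaya algebras, and approximation results of Gabber--Ramero. It concludes with the tilting equivalence \cite{Sch12} and Huber's comparison theorems for adic spaces.
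\item \v{C}esnavi\v{c}ius--Scholze \cite{CS24} deduce the theorem from their more general purity for flat cohomology. This avoids a separate treatment of dimension $3$, but it requires perfectoid rings, prismatic Dieudonn\'e theory, and animated rings.
\end{enumerate}

We use none of these results. Our inputs, listed in \S\ref{inputs}, are standard facts about reflexive modules, Azumaya algebras, and gerbes, together with the existence theorem.

A Lefschetz argument reduces dimension $\ge 5$ to dimension $4$, so the work is in dimensions $3$ and~$4$. There we represent a nonzero class by an Azumaya algebra $\cB$ defined away from codimension $3$, and we fix a regular surface $\Sigma\subset\Spec R$. To a locally free $\cB$-module $\cM$ we attach an integer $c(\cM)\ge 0$, which measures the failure of its sections over the punctured surface to extend to the ambient space. Over the punctured surface the endomorphisms of $\cM$ form a matrix algebra. Because the class is nonzero, some idempotent of this algebra fails to lift to an infinitesimal neighborhood. In dimension $3$ the surface is a divisor, and modifying $\cM$ along it by means of the idempotent lowers $c(\cM)$. This is already a contradiction if $c(\cM)$ was minimal.

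In dimension $4$ we first turn $\Sigma$ into a divisor by blowing it up. The class remains nonzero at some closed point of the blowup, and we modify $\cM$ there. This lowers either $c(\cM)$ or a second integer, except in one situation. If that situation persists forever, then the successive points lie on the strict transforms of a regular hypersurface. The class vanishes on this hypersurface by the $3$-dimensional case, and Hensel's lemma shows that it vanishes after finitely many blowups.

Our contribution is the argument in dimension $4$, and several of its ingredients have precedents. Improving a bundle by elementary modifications is the method of Langton \cite{Lan75}. We claim no novelty in dimension $3$, where the argument is in the spirit of the work of Gabber \cite[Ch.~I]{Gab81} and Swan \cite{Swa88} on projective modules over $R[\frac1x]$. The integer $c$ is a local second Chern number, akin to the Euler characteristic of coherent triples used in \cite{SP} to prove Koll\'ar's Lefschetz theorem for local Picard groups. The step from dimension $4$ upwards follows the method of \cite{SGA2}, and the behavior of Brauer groups under blowups is a classical theme \cite[\S7]{Gro68}. From \cite{Ces19} we borrow the device of completing along one parameter at a time and the formulations of the global statements.

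\begin{pp}[Notation and conventions]
We write $\Br(X):=H^2_\et(X,\bG_m)$. The punctured spectrum of a local ring $R$ is $U_R$, and $\ell(-)$ denotes length. An open subscheme is \emph{big} if it contains all the points of height $\le 1$. For a module $\cG$ on $X$ and an $X$-scheme $Y$, we write $\cG_Y$ for the pullback and $H^q(Y,\cG)$ for $H^q(Y,\cG_Y)$. Reflexive modules are coherent by definition.
\end{pp}

\begin{pp}[The inputs]\label{inputs}
Besides basic commutative algebra and the formal properties of \'etale cohomology, we use the following facts.
\begin{enumerate}[label=(F\arabic*)]
\item\label{F-refl} On a Noetherian regular scheme $X$, a reflexive module is locally free at the points of height $\le 2$, and everywhere if its rank is $1$. For a big open $V\subset X$, restriction and pushforward are inverse equivalences between reflexive modules on $X$ and on $V$. If $X$ is affine, the reflexive modules are the kernels of maps between finite free modules. See \cite[\S1]{Har80}.
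\item\label{F-depth} For a Cohen--Macaulay local ring $S$ of dimension $d\ge 2$, we have $H^0(U_S,\cO)=S$ and $H^q(U_S,\cO)=0$ for $0<q<d-1$. See \cite[III]{SGA2}.
\item\label{F-Az} Azumaya algebras over a strictly Henselian local ring are matrix algebras \cite[IV.1]{Mil80}. A central simple algebra of degree $n$ that has a module of dimension $n$ is split. For a separably closed field $\kappa$, we have $\Br(\bP^1_\kappa)=0$ \cite[5.8]{Gro68}.
\item\label{F-tw} For $X$ Noetherian and $\alpha\in\Br(X)$, a choice of a gerbe in the class $\alpha$ gives the notion of a \emph{twisted sheaf}, which \'etale locally is an ordinary $\cO$-module. The sheaf of homomorphisms between two twisted sheaves is an ordinary $\cO_X$-module. A twisted line bundle exists if and only if $\alpha=0$. For a twisted vector bundle $\cT$ of positive rank, $\sEnd(\cT)$ is an Azumaya algebra of class $\alpha$. A quasi-coherent twisted sheaf is the union of its coherent subsheaves, and some coherent twisted sheaf has support $X$. See \cite[\S3.1]{Lie08}.
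\item\label{F-GAGA} For a scheme $P$ proper over a complete Noetherian local ring $(R,\fm)$, coherent modules on $P$ are equivalent to compatible systems of coherent modules on the $P_{R/\fm^i}$ \cite[5.1.4]{EGA}.
\end{enumerate}
Suppose that $X$ is Noetherian, integral, and regular, with function field $K$. By forming double duals in \ref{F-tw}, we see that nonzero reflexive twisted sheaves exist and, with \ref{F-refl}, that a twisted line bundle over $K$ extends to one on $X$. Thus $\Br(X)\to\Br(K)$ is injective, a fact we use without comment.

Finally, the local lifts of a twisted line bundle along a square-zero ideal $\cJ$ form a $\cJ$-gerbe. Hence a global lift exists whenever $H^2(\cJ)=0$.
\end{pp}

\section{Passage to a complete ring}

The following lemma expresses the vanishing of a Brauer class through the existence of a simple root of a polynomial, a condition to which Hensel's lemma applies. It replaces approximation theorems of the type of \cite{Elk73}, both here and at the end of the argument in dimension $4$.

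\begin{lemma}\label{poly}
For a map $\Lambda\to\Lambda'$ of regular domains whose kernel has height $\le 1$ and a class $\alpha\in\Br(\Lambda)$ that vanishes over $\Lambda'$, there is a polynomial $\chi\in\Lambda[X_1,\dotsc,X_r][T]$, monic in $T$ of some degree $n\ge 1$, such that
\begin{enumerate}[label={\upshape(\alph*)}]
\item $\chi(a';T)=T^{n-1}(T-1)$ for some $a'\in(\Lambda')^r$;
\item if $a\in\Lambda^r$ and $\chi(a;T)$ has a simple root in a field $L\supset\Lambda$, then $\alpha$ vanishes over $L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g\colon Y\to\Spec\Lambda$ be an affine \'etale cover that carries a twisted line bundle $\cL$. Since $g^*g_*\cL\to\cL$ is surjective, so is $g^*\cT\to\cL$ for some coherent $\cT\subset g_*\cL$. Then $\cT$ is torsion free and $\cL$ is a direct summand of $g^*\cT$. In particular, the evaluation map
\[
N:=\Gamma(\Spec\Lambda,\cT\otimes\cT^\vee)\to\Lambda
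\]
is surjective. Untwisting $\cT$ and $\cT^\vee$ over $\Lambda'$ by a twisted line bundle gives $\Lambda'$-modules $Q$ and $Q'$ with $N\otimes_\Lambda\Lambda'=Q\otimes_{\Lambda'}Q'$. Some finite sum of pure tensors in this module evaluates to $1$. After replacing $\cT$ by a direct sum of copies of itself, we may assume that a single pure tensor $w$ does.

Let $n$ be the rank of $\cT$ and let $\nu_1,\dotsc,\nu_r$ generate $N$. At every prime $\fp$ of height $\le 1$ the sheaf $\cT$ is locally free, so $N_\fp$ is an Azumaya algebra of degree $n$ and class $\alpha$. The reduced characteristic polynomial $\chi$ of $\sum X_i\nu_i$ therefore has coefficients in $\bigcap_\fp\Lambda_\fp=\Lambda$.

For (a), write $w=\sum a_i'\nu_i$. The map $\Lambda\to\Frac\Lambda'$ factors through one of the $\Lambda_\fp$. Over $\Frac\Lambda'$ the element $w$ is thus an idempotent matrix of rank $1$, and $\chi(a';T)$ is its characteristic polynomial.

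For (b), let $\lambda$ be the simple root. The value of $\chi(a;T)/(T-\lambda)$ at $\sum a_i\nu_i\in N\otimes_\Lambda L$ becomes a matrix of rank $1$ over $\overline{L}$. It generates a left ideal of dimension $n$, so $N\otimes_\Lambda L$ is split.
\end{proof}

\begin{prop}\label{completion}
For a Henselian, regular, local ring $R$, the map $\Br(U_R)\to\Br(U_{\widehat R})$ is injective.
\end{prop}

\begin{proof}
One obtains $\widehat R$ by completing successively along the members of a regular system of parameters, and the intermediate rings are again Henselian, regular, and local. It therefore suffices to treat the $f$-adic completion $R'$ of $R$, where $f$ is a nonzero element of the maximal ideal.

Let $\alpha\in\Br(U_R)$ vanish on $U_{R'}$, and apply Lemma \ref{poly} to $R[\frac1f]\to R'[\frac1f]$. The source is dense in the target for the topology defined by the $f^iR'$, and $R[\frac1f]\cap fR'=fR$. Hence any $a\in R[\frac1f]^r$ close enough to $a'$ satisfies
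\[
\chi(a;T)\in T^{n-1}(T-1)+fR[T].
\]
By Hensel's lemma, this polynomial has a simple root in $R$. So $\alpha$ vanishes over $\Frac R$, and $\alpha=0$.
\end{proof}

\section{Passage to a blowup or to a hypersurface}

We need two ways of moving a nonzero Brauer class to another local ring. Lemma \ref{extend} and Proposition \ref{blowup} will move it to a point of a blowup, while Proposition \ref{lefschetz} moves it to a hypersurface.

\begin{lemma}\label{extend}
For a Noetherian, integral, regular scheme $X$, a big open $V\subset X$, and an $\alpha\in\Br(V)$ that does not extend to $X$, there are a point $s\in X\setminus V$ and a nonzero class in $\Br(U_{\cO^\sh_{X,s}})$ that agrees generically with the pullback of $\alpha$.
\end{lemma}

\begin{proof}
By \ref{F-refl}, the inclusion $\iota\colon V\to X$ satisfies $\iota_*\bG_m=\bG_m$ and $R^1\iota_*\bG_m=0$. For every open $X'\supset V$, the Leray spectral sequence thus gives an exact sequence
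\[
\Br(X')\to\Br(V)\to H^0(X',R^2\iota_*\bG_m).
\]
Let $Z\subset X\setminus V$ be the support of the section of $R^2\iota_*\bG_m$ defined by $\alpha$. It is closed, and $\alpha$ extends to $X\setminus Z$, so $Z\neq\emptyset$. For a generic point $s$ of $Z$, we may pull this extension back to $U_{\cO^\sh_{X,s}}$. The result is nonzero because its restriction to the preimage of $V$ is the germ of our section at $s$.
\end{proof}

\begin{prop}\label{blowup}
For a complete, regular, local ring $(R,\fm)$ with a separably closed residue field $\kappa$ and two members $x,y$ of a regular system of parameters, the blowup $P$ of $(x,y)$ has $\Br(P)=0$.
\end{prop}

\begin{proof}
The scheme $P$ is regular and its closed fiber is $\bP^1_\kappa$. Fix a class in $\Br(P)$ and a coherent twisted sheaf $\cT$ of generic rank $n>0$. Since $\Br(\bP^1_\kappa)=0$ and coherent modules on a curve have no $H^2$, there are compatible twisted line bundles $\cL_i$ on the $P_{R/\fm^i}$. By \ref{F-GAGA}, the modules $(\cT/\fm^i\cT)\otimes\cL_i^{-1}$ come from a coherent $\cO_P$-module $\cF$ with an action of $\sEnd(\cT)$.

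Over the completed local ring at a closed point of $P$ the gerbe is trivial, and there $\cF$ and $\cT$ have the same Hilbert--Samuel function. So $\cF$ has generic rank $n$, and $\sEnd(\cT)$ is generically split by \ref{F-Az}.
\end{proof}

\begin{prop}\label{lefschetz}
For a complete, regular, local ring $(R,\fm)$ of dimension $\ge 5$, a class in $\Br(U_R)$ that vanishes on $U_{R/f}$ for every $f\in\fm\setminus\fm^2$ is zero.
\end{prop}

\begin{proof}
Let $\cT$ be a reflexive twisted sheaf of rank $n>0$. On an affine \'etale cover of $U_R$ it is the kernel of a map of finite free modules. By prime avoidance, some $f\in\fm\setminus\fm^2$ is a nonzerodivisor on the cokernel of this map. The kernel then commutes with reduction modulo $f$, so $\cT/f\cT$ is reflexive on $U_{R/f}$. By \ref{F-depth}, we have $H^2(U_{R/f},\cO)=0$, so there are compatible twisted line bundles $\cL_i$ on the $U_{R/f^i}$. Set $\cF_i:=(\cT/f^i\cT)\otimes\cL_i^{-1}$.

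The $R/f$-module $F:=H^0(U_{R/f},\cF_1)$ is reflexive, so it fits into an exact sequence
\[
0\to F\to(R/f)^a\to(R/f)^b\to D\to 0.
\]
It follows that $H^1(U_{R/f},\cF_1)\cong H^2_\fm(F)\cong H^0_\fm(D)$ has finite length.

Fix a finite affine open cover of $U_R$. Let $C^\bullet$ be the inverse limit of the \v{C}ech complexes of the $\cF_i$, and let $H^q$ be its cohomology. The exact sequences $0\to\cF_i\xrightarrow{f}\cF_{i+1}\to\cF_1\to 0$ show that $C^\bullet$ has no $f$-torsion and that $C^\bullet/fC^\bullet$ is the \v{C}ech complex of $\cF_1$. We get exact sequences
\begin{equation}\label{les}
0\to H^q/fH^q\to H^q(U_{R/f},\cF_1)\to H^{q+1}.
\end{equation}
For $q\le 1$, finitely many cocycles $z_\mu$ therefore generate $H^q/fH^q$. They even generate $H^q$: any cocycle has the form $\sum r_\mu z_\mu+\partial w+fz'$ with $z'$ a cocycle, and iteration gives series that converge in $R$ and in $C^{q-1}$.

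Now localize \eqref{les} at the prime $(f)$. For $q=1$, Nakayama's lemma gives $H^1_{(f)}=0$. For $q=0$, we then find that $H^0_{(f)}$ is free of rank $n$ over the discrete valuation ring $R_{(f)}$. Since $\Gamma(U_R,\sEnd(\cT))$ acts on $H^0$, the algebra $\sEnd(\cT)$ is generically split by \ref{F-Az}.
\end{proof}

\section{Elementary modifications along a divisor}

In this section we define the integer $c$ and find out how to lower it. The outcome is Proposition~\ref{modify}, which serves in both dimensions $3$ and $4$. We start with an observation that goes back to \cite{AG60}.

\begin{lemma}\label{free}
For a strictly Henselian, regular, local ring $S$ and an Azumaya algebra $\cA$ on a big open $V\subset\Spec S$, if the $S$-module $A:=\Gamma(V,\cA)$ is free, then $A$ is a matrix algebra over $S$. The freeness is automatic if $\dim S=2$.
\end{lemma}

\begin{proof}
The map $A\otimes_SA^{\mathrm{op}}\to\End_S(A)$ of free modules is an isomorphism over $V$, and hence over $S$. So $A$ is Azumaya and \ref{F-Az} applies. The last claim follows from \ref{F-refl}.
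\end{proof}

\begin{pp}[The setup]\label{setup}
For the rest of this section, we fix
\begin{itemize}
\item a complete, regular, local ring $(R,\fm)$ of dimension $d\in\{3,4\}$ whose residue field is separably closed;
\item an ideal $I$ generated by $d-2$ members of a regular system of parameters, the first of which we call $x$, so that $R/I$ is regular of dimension $2$;
\item an open $W\subset U_R$ that contains $U_{R/I}$ and all the points of height $\le 2$.
\end{itemize}
If $d=3$, then $I=(x)$ and $W=U_R$. If $d=4$ and $I=(x,y)$, then $U_R\setminus W$ is a finite set of primes, none of which contains $I$. Each of them contains $y+x^N$ for at most one $N\ge 1$, so
\begin{equation}\label{avoid}
U_{R/(y+x^N)}\subset W\quad\text{for all large }N.
\end{equation}
For a vector bundle $\cG$ on $W$, the restriction map
\[
\rho\colon\Gamma(W,\cG)\otimes_RR/I\to\Gamma(U_{R/I},\cG)
\]
is a map of finite $R$-modules by \ref{F-refl}, and it is an isomorphism away from $\fm$. We set
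\[
c(\cG):=\ell(\Coker\rho)-\ell(\Ker\rho).
\]
This integer depends on $I$ but not on the choice of $x$. If $d=3$, then $\rho$ is injective.
\end{pp}

\begin{lemma}\label{slice}
If $d=4$ and $I=(x,y)$ with $U_{R/y}\subset W$, then $c(\cG)=c(\cG_{U_{R/y}})$, where the right side is formed for the ideal $(x)\subset R/y$. In particular, $c(\cG)\ge 0$ for both values of $d$.
\end{lemma}

\begin{proof}
The map $\Gamma(W,\cG)/y\to\overline G:=\Gamma(U_{R/y},\cG)$ is injective, and its cokernel $Q$ has finite length. Since $x$ is a nonzerodivisor on $\overline G$, the snake lemma gives an exact sequence
\[
0\to\Ker(x\colon Q\to Q)\to\Gamma(W,\cG)\otimes_RR/I\to\overline G/x\overline G\to Q/xQ\to 0.
\]
Its outer terms have the same length, and $\overline G/x\overline G$ is a submodule of $\Gamma(U_{R/I},\cG)$ of colength $c(\cG_{U_{R/y}})$. This proves the equality. Nonnegativity is clear for $d=3$ and follows for $d=4$ by \eqref{avoid}.
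\end{proof}

\begin{lemma}\label{length}
For vector bundles $x\cG\subset\cG'\subset\cG$ on $W$ such that $\cG/x\cG\to\cG/\cG'$ has a section,
\[
c(\cG')=c(\cG)-\varepsilon,\quad\text{where}\quad\varepsilon:=\ell\bigl(\Coker\bigl(\Gamma(U_{R/I},\cG')\to\Gamma(U_{R/I},\cG'/x\cG)\bigr)\bigr).
\]
\end{lemma}

\begin{proof}
If $d=4$, choose $y$ as in Lemma \ref{slice}. It is a nonzerodivisor on the summand $\cG/\cG'$ of $\cG/x\cG$, so the hypotheses persist on $U_{R/y}$. We may therefore assume that $d=3$.

Set $G:=\Gamma(W,\cG)$ and $G':=\Gamma(W,\cG')$. Let $a$ and $b$ be the colengths, both finite, of the inclusions
\[
G'/xG\subset\Gamma(W,\cG'/x\cG)\qquad\text{and}\qquad G/G'\subset\Gamma(W,\cG/\cG').
\]
Consider the exact sequences
\[
0\to\cG'/x\cG\to\cG/x\cG\to\cG/\cG'\to 0,\qquad 0\to\cG/\cG'\xrightarrow{x}\cG'/x\cG'\to\cG'/x\cG\to 0.
\]
The analogous exact sequences for $G$ and $G'$ inject termwise into their global sections. The first sequence splits, so $c(\cG)=a+b$. On global sections, the last map of the second sequence has an image of colength $\varepsilon$, so $c(\cG')=b+(a-\varepsilon)$.
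\end{proof}

\begin{pp}[Bundles over an Azumaya algebra]\label{bundles}
We also fix an Azumaya algebra $\cB$ on $W$. A \emph{$\cB$-bundle} is a right $\cB$-module $\cM$ that is a vector bundle of positive rank on $W$. By Morita theory,
\[
\cE:=\sEnd_\cB(\cM)
\]
is an Azumaya algebra with the same Brauer class as $\cB$, and its formation commutes with base change. For an ideal $J\subset R$ with radical $I$, we say that $\cM$ is \emph{constant modulo $J$} if the restriction of $\cE$ to $U_{R/J}$ is a free $\cO$-module. Every $\cM$ is constant modulo $I$, since $\Gamma(U_{R/I},\cE)$ is a matrix algebra over $R/I$ by Lemma \ref{free}.
\end{pp}

\begin{lemma}\label{constant}
Let $\cM$ be a $\cB$-bundle and let $J$ be an ideal with radical $I$.
\begin{enumerate}[label={\upshape(\alph*)}]
\item If $\cM$ is constant modulo $J$, then every idempotent of $\Gamma(U_{R/I},\cE)$ lifts to an idempotent of $\Gamma(U_{R/J},\cE)$. If it is not, then some idempotent has no lift at all to $\Gamma(U_{R/J},\cE)$.
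\item If the class of $\cB$ is nonzero, then there is a largest $j\ge 1$ such that $\cM$ is constant modulo $I^j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $\cE$ is free on $U_{R/J}$, then $\Gamma(U_{R/J},\cE)\to\Gamma(U_{R/I},\cE)$ is surjective because $\Gamma(U_{R/I},\cO)=R/I$. Its kernel is nilpotent, so idempotents lift to idempotents. Conversely, a matrix algebra is spanned by its idempotents $E_{aa}$ and $E_{aa}+E_{ab}$ with $a\neq b$. If these lift, then so does a basis, and the lift trivializes $\cE$ on $U_{R/J}$.

(b) Set $E:=\Gamma(W,\cE)$, a reflexive $R$-module. The rings $R/I^i$ are Cohen--Macaulay of dimension $2$, so \ref{F-depth} gives $\Gamma(U_{R/I^i},\cE)=\Hom_R(E^\vee,R/I^i)$. Since $R$ is complete,
\[
E=\Hom_R(E^\vee,R)=\varprojlim\nolimits_i\Gamma(U_{R/I^i},\cE).
\]
Suppose that $\cM$ is constant modulo every $I^i$. Then the $i$-th term of the limit is a free $R/I^i$-module that reduces to the preceding term. So $E$ is free, and the class of $\cB$ vanishes by Lemma \ref{free}.
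\end{proof}

\begin{prop}\label{modify}
Let $\cM$ be a $\cB$-bundle, let $J$ be an ideal with radical $I$ that contains $x$, and let $j\ge 1$. If some idempotent $e\in\Gamma(W,\cE/x^j\cE)$ does not lift to $\Gamma(W,\cE/x^jJ\cE)$, then there is a $\cB$-bundle $\cM'$ such that either
\begin{enumerate}[label={\upshape(\arabic*)}]
\item $c(\cM')<c(\cM)$; or
\item $c(\cM')=c(\cM)$ and $\cM'$ is not constant modulo $J$.
\end{enumerate}
In particular, if $J=I$, then {\upshape(1)} holds.
\end{prop}

\begin{proof}
Set $t:=x^j$ and choose local lifts $e_\mu$ of $e$ to $\cE$. The obstruction to lifting $e$ modulo $tJ$ is the class
\[
0\neq\delta\in H^1(U_{R/J},\cE)\quad\text{of the cocycle}\quad(e_\mu-e_\nu)/t\bmod J.
\]
The $e_\mu^2$ lift $e$ too, so $\delta=e\delta+\delta e$, and hence $\delta=(1-e)\delta e+e\delta(1-e)$. After possibly replacing $e$ by $1-e$, we may assume that $(1-e)\delta e\neq 0$.

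Write $\cM/t\cM=\cF\oplus\cF'$, where $\cF$ is the image of $e$ and $\cF'$ is its kernel. Set
\[
\cM_i:=\Ker(\cM\to\cF'/x^i\cF')\quad\text{for }0\le i\le j,\qquad\cM':=\cM_j.
\]
These are $\cB$-bundles because $\cF'/x^i\cF'$ is locally free over $\cO/x^i$. There is an exact sequence
\begin{equation}\label{ext}
0\to\cF'\xrightarrow{t}\cM'/t\cM'\to\cF\to 0.
\end{equation}
Each $e_\mu$ maps $\cM$ into $\cM'$, and the induced map $\cF\subset\cM/t\cM\to\cM'/t\cM'$ is a local splitting of \eqref{ext}. The differences of these splittings show that the restriction of \eqref{ext} to $U_{R/J}$ has extension class $(1-e)\delta e$. Thus \eqref{ext} has no $\cB$-linear splitting over $U_{R/J}$.

For $i<j$, we have $x\cM_i\subset\cM_{i+1}\subset\cM_i$, and the map $\cM_i/x\cM_i\to\cM_i/\cM_{i+1}\cong\cF'/x\cF'$ has the section
\[
\cF'/x\cF'\subset\cM/x\cM\xrightarrow{x^i}\cM_i/x\cM_i.
\]
Lemma \ref{length} therefore gives $c(\cM')\le c(\cM_{j-1})\le\dots\le c(\cM_0)=c(\cM)$.

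Suppose that $c(\cM')=c(\cM)$. Since $\cM'/x\cM_{j-1}=\cF/x\cF$, the same lemma shows that
\[
\Gamma(U_{R/I},\cM')\to\Gamma(U_{R/I},\cF)
\]
is surjective. The target is free over $R/I$, so it is projective over the matrix algebra $\Gamma(U_{R/I},\cB)$. Hence \eqref{ext} splits $\cB$-linearly over $U_{R/I}$. In other words, over $U_{R/I}$ the $\cB$-module $\cM'$ has an idempotent endomorphism whose image maps isomorphically onto $\cF$. If $\cM'$ were constant modulo $J$, this would lift to an idempotent over $U_{R/J}$ by Lemma \ref{constant}~(a). By Nakayama's lemma, the image of the lift would still map isomorphically onto $\cF$, and \eqref{ext} would split over $U_{R/J}$. So (2) holds.
\end{proof}

\section{Passage to a tower of blowups}

We now prove Theorem \ref{local} by examining a minimal counterexample. Up to dimension $3$, no blowup is needed.

\begin{prop}\label{low}
For a strictly Henselian, regular, local ring $R$ of dimension $2$ or $3$, we have $\Br(U_R)=0$.
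\end{prop}

\begin{proof}
Reflexive twisted sheaves on $U_R$ are locally free, so every class is that of an Azumaya algebra $\cB$. Lemma \ref{free} then settles dimension $2$.

In dimension $3$, Proposition \ref{completion} lets us assume that $R$ is complete. Suppose that the class of $\cB$ is nonzero, fix $I=(x)$ as in \S\ref{setup}, and choose a $\cB$-bundle $\cM$ with $c(\cM)$ minimal. By Lemma \ref{constant}, for some $j\ge 1$ there is an idempotent section of $\cE/x^j\cE$ that does not lift to $\cE/x^{j+1}\cE$. Proposition~\ref{modify} with $J=I$ contradicts the minimality.
\end{proof}

\begin{pp}[Minimal counterexamples in dimension $4$]
A \emph{counterexample} is a tuple $(R,x,I,W,\cB,\cM)$ as in \S\ref{setup} and \S\ref{bundles} such that $\dim R=4$ and the class of $\cB$ is nonzero. We attach to it the pair
\[
c:=c(\cM)\in\bZ_{\ge 0},\qquad k:=\sup\{i\ge 1\mid\cM\text{ is constant modulo }(x)+I^i\}\in\bZ_{\ge 1}\cup\{\infty\}.
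\]
A counterexample is \emph{minimal} if its pair $(c,k)$ is lexicographically the smallest among all counterexamples, over all rings $R$. If there is a counterexample, then there is a minimal one.
\end{pp}

\begin{lemma}\label{step}
For a minimal counterexample $(R,x,I,W,\cB,\cM)$ with $I=(x,y)$ and residue field $\kappa$, there is a $\overline\lambda\in\kappa$ with the following property. For every lift $\lambda\in R$ of $\overline\lambda$, there is a minimal counterexample $(R',x,I',W',\cB_{W'},\cM')$ in which $R'$ is the completion of $R[\frac yx]$ at the maximal ideal $(\fm,\frac yx-\lambda)$, the ideal $I'$ is $(x,\frac yx-\lambda)$, and $W'$ is the preimage of $W$.
\end{lemma}

\begin{proof}
\emph{Step 1: an obstructed idempotent.} By Lemma \ref{constant}~(b), there is a largest $j$ such that $\cM$ is constant modulo $I^j$, and clearly $j\le k$. By Lemma \ref{constant}~(a), some idempotent of $\Gamma(U_{R/I},\cE)$ does not lift modulo $I^{j+1}$. If $j=k$, we choose one that does not even lift modulo $(x,y^{j+1})$. We lift it to an idempotent $e\in\Gamma(U_{R/I^j},\cE)$. With $H:=H^1(U_{R/I},\cE)$, the obstruction to lifting $e$ modulo $I^{j+1}$ is a nonzero element
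\begin{equation}\label{obs}
\textstyle\sum_{i=0}^j\xi_i\otimes x^{j-i}y^i\in H\otimes_{R/I}I^j/I^{j+1}.
\end{equation}
The coefficient $\xi_j$ is the obstruction to lifting $e$ from $U_{R/(x,y^j)}$ to $U_{R/(x,y^{j+1})}$. Thus
\begin{equation}\label{top}
\xi_j\neq 0\quad\text{if}\quad j=k.
\end{equation}

\emph{Step 2: a point of the blowup.} Let $P$ be the blowup of $I$. The complement of the preimage of $W$ in $P$ consists of the closed fiber $\bP^1_\kappa$ and finitely many points of height $3$, so it has codimension $3$. The class of $\cB$ is generically nonzero, so by Proposition \ref{blowup} it does not extend to $P$. Let $s\in P$ be a point given by Lemma \ref{extend}. By Proposition \ref{low}, it has height $4$, so it is a closed point of $\bP^1_\kappa$. Its residue field is separably closed, so $R':=\widehat\cO_{P,s}$ is also the completion of $\cO^\sh_{P,s}$. Let $W'\subset U_{R'}$ be the preimage of $W$, which contains all the points of height $\le 2$. By Proposition \ref{completion}, the class of $\cB_{W'}$ is nonzero.

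Set $(u,v):=(x,y)$ if $s$ lies in the chart $\Spec R[\frac yx]$. Otherwise, we say that $s$ is \emph{at infinity} and set $(u,v):=(y,x)$. In both cases $s$ is the maximal ideal $(\fm,\phi)$ of $R[T]/(uT-v)$, where $\phi\in R[T]$ is monic of some degree $q$ and irreducible modulo $\fm$. Only $\phi\bmod\fm$ is determined by $s$, and we allow any monic lift, except that we take $\phi=T$ if $s$ is at infinity. We have
\begin{equation}\label{quot}
IR'=uR'\qquad\text{and}\qquad R'/(u,\phi^m)=(R/I)[T]/(\phi^m)\quad\text{for }m\ge 1.
\end{equation}
With $I':=(u,\phi)$, the ring $R'/I'$ is thus regular of dimension $2$ and finite over $R/I$. In particular, $U_{R'/I'}\subset W'$. It follows that $(R',u,I',W',\cB_{W'},\cM_{W'})$ is a counterexample.

\emph{Step 3: we have $c(\cM_{W'})=c(\cM)$.} By \eqref{avoid}, some $\psi:=\phi+u^N$ with $N\ge 1$ satisfies $U_{R'/\psi}\subset W'$. The ring $\widetilde R:=R[T]/(\psi)$ is finite flat over $R$ and is regular local with maximal ideal $\fm\widetilde R$. Base change to $\widetilde R$ commutes with global sections and preserves lengths. So the pullback of $\cM$ to $W_{\widetilde R}$ has the invariant $c(\cM)$ with respect to the ideal $I\widetilde R=(u,uT-v)$. Moreover,
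\[
\widetilde R/(uT-v)\cong R'/\psi
\]
as $R$-algebras, and the punctured spectrum of this ring maps into $W$. By Lemma \ref{slice}, applied over $\widetilde R$ and over $R'$, both $c(\cM)$ and $c(\cM_{W'})$ equal $c(\cM_{U_{R'/\psi}})$.

\emph{Step 4: the modification.} By \eqref{quot}, the idempotent $e$ pulls back to an idempotent section of $\cE_{W'}/u^j\cE_{W'}$. For $J:=(u,\phi^m)$, the obstruction to lifting this section modulo $u^jJ$ lies in
\[
H^1(U_{R'/J},\cE)=H[T]/\phi^mH[T].
\]
It is obtained by pulling back \eqref{obs} and dividing by $u^j$. Hence it is the class of
\[
\xi(T):=\begin{cases}\sum_i\xi_iT^i&\text{if $s$ is not at infinity,}\\ \sum_i\xi_iT^{j-i}&\text{if $s$ is at infinity.}\end{cases}
\]
This polynomial is nonzero of degree $\le j$, so its class is nonzero for $m:=\lfloor j/q\rfloor+1$. Proposition~\ref{modify} then gives a $\cB_{W'}$-bundle $\cM'$, and with it a counterexample whose pair we call $(c',k')$. Step~3 and minimality rule out alternative (1). Thus $c'=c$ and $\cM'$ is not constant modulo $J=(u)+(I')^m$. By minimality again,
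\[
k\le k'\le m-1\le j/q\le j\le k.
\]
Consequently, $q=1$, $j=k$, and the new counterexample is minimal.

It remains to see that $s$ is not at infinity. If it were, then $\xi(0)=\xi_j$ would be nonzero by \eqref{top}. Proposition \ref{modify} would then apply with $J=(u,T)=I'$ and would lower $c$, which is impossible. So $u=x$ and $\phi=T-\lambda$, as desired.
\end{proof}

\begin{thm}\label{local-pf}
Every strictly Henselian, regular, local ring $R$ of dimension $d\ge 2$ has $\Br(U_R)=0$.
\end{thm}

\begin{proof}
By Proposition \ref{completion}, we may assume that $R$ is complete. Proposition \ref{low} covers $d\le 3$, and Proposition \ref{lefschetz} reduces any $d\ge 5$ to $d-1$. So let $d=4$ and suppose that $\Br(U_R)\neq 0$.

Choose a nonzero reflexive twisted sheaf $\cT$ for a nonzero class, and let $W\subset U_R$ be the locus where it is locally free. Choose an $x\in\fm\setminus\fm^2$ outside the finitely many primes of $U_R\setminus W$, and let $I$ be generated by $x$ and one more regular parameter. With $\cM:=\cB:=\sEnd(\cT_W)$, we obtain a counterexample. Hence there is a minimal one, which we denote by $(R_0,x,(x,y_0),W_0,\cB_0,\cM_0)$.

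By iterating Lemma \ref{step}, we obtain minimal counterexamples over a tower of rings
\[
R_0\subset R_1\subset R_2\subset\dotsb
\]
whose Azumaya algebras are the pullbacks of $\cB_0$ and whose ideals are $(x,y_i)$, where $y_{i+1}=\frac{y_i}{x}-\lambda_i$. All the $R_i$ have the same residue field, so we may and do choose every $\lambda_i$ in $R_0$. Since $R_0$ is complete, we may form
\[
\textstyle z:=y_0-\sum_{i\ge 0}\lambda_ix^{i+1}\in R_0.
\]
The identities $y_0=\lambda_0x+\dots+\lambda_{i-1}x^i+x^iy_i$ show that
\begin{equation}\label{div}
z\in x^iR_i\quad\text{for every }i.
\end{equation}
Moreover, $(x,z)=(x,y_0)$, so $R_0/z$ is regular of dimension $3$ and $x$ is nonzero in it.

By Lemma \ref{extend} and Proposition \ref{low}, the class of $\cB_0$ extends to an $\alpha\in\Br(U_{R_0})$. By Proposition~\ref{low} again, $\alpha$ vanishes on $U_{R_0/z}$. We apply Lemma \ref{poly} to the surjection $R_0[\frac1x]\to(R_0/z)[\frac1x]$ and lift $a'$ to an $a\in R_0[\frac1x]^r$. For some $N$, we then have
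\[
\chi(a;T)-T^{n-1}(T-1)\in zx^{-N}R_0[T]\subset xR_{N+1}[T],
\]
where the inclusion comes from \eqref{div}. By Hensel's lemma, $\chi(a;T)$ has a simple root in $R_{N+1}$. So $\alpha$ vanishes over $\Frac R_{N+1}$, which contradicts the fact that our tuple over $R_{N+1}$ is a counterexample.
\end{proof}

\section{Global consequences}\label{sec-global}

The passage from the local theorem to the global ones is well known (compare with \cite[\S6]{Ces19}), and we include it to make the proof complete. Open immersions into a locally Noetherian scheme are quasi-compact, so the following statement contains Theorem \ref{main}.

\begin{thm}\label{global}
Let $G$ be a torus over a scheme $X$, and let $Z\subset X$ be a closed subscheme such that $\iota\colon X\setminus Z\to X$ is quasi-compact. If the rings $\cO_{X,z}$ with $z\in Z$ are all regular of dimension $\ge 2$, then
\[
H^q_\et(X,G)\to H^q_\et(X\setminus Z,G)
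\]
is bijective for $q\le 2$ and injective for $q=3$.
\end{thm}

\begin{proof}
By the Leray spectral sequence, it suffices to show that $G\cong\iota_*G$ and $R^1\iota_*G=R^2\iota_*G=0$. We check this on stalks, and only the points $z\in Z$ matter. Set $R:=\cO^\sh_{X,z}$ and let $V\subset\Spec R$ be the preimage of $X\setminus Z$. Since $\iota$ is quasi-compact, the stalk of $R^q\iota_*G$ is $H^q_\et(V,G)$. The torus splits over $R$, so we may assume that $G=\bG_m$.

The assumption on $Z$ makes $V$ a big open of the regular scheme $\Spec R$. Thus $H^0(V,\bG_m)=R^\times$ and $\Pic(V)=0$ by \ref{F-refl}. By Lemma \ref{extend} and Theorem \ref{local-pf}, every class in $\Br(V)$ comes from $\Br(R)=0$.
\end{proof}

\begin{cor}
If $X$ is a Noetherian, integral, regular scheme with function field $K$, then $\Br(X)$ is the intersection in $\Br(K)$ of the groups $\Br(\cO_{X,s})$ for the points $s\in X$ of height $1$.
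\end{cor}

\begin{proof}
A class in the intersection spreads out to a neighborhood of each point of height $\le 1$. If it extends to two nonempty opens, then the two extensions agree on the overlap because they agree over $K$, so it extends to the union by the Mayer--Vietoris sequence. The largest open to which it extends is therefore big, and Theorem \ref{global} shows that this open is $X$.
\end{proof}

\begin{rem}
The refinement \cite[Thm.~1.4]{Ces19} follows as well. For a torus $G$ over a Henselian, regular, local ring $R$ of dimension $\ge 2$ with residue field $\kappa$, Theorem \ref{global} and \cite[11.7]{Gro68} give
\[
H^q_\et(U_R,G)\cong H^q_\et(R,G)\cong H^q_\et(\kappa,G)\quad\text{for }q=1,2.
\]
The last group vanishes if $\kappa$ is a field of dimension $\le 1$, by \cite[IX, Thm.~9 and X, Prop.~11]{Ser79}.
\end{rem}

\end{document}
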